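\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[letterpaper]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}

\begin{document}

\title[Symplectic classes with vanishing top power]{Topological symplectic manifolds\\ whose symplectic class has vanishing top power}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The cohomology class $a$ of a symplectic form on a closed $2n$-manifold $M$ satisfies $\langle a^n,[M]\rangle>0$. We show that this obstruction disappears when the transition maps are only required to be $C^0$-limits of symplectic maps. For large $n$ we construct closed topological symplectic manifolds, smooth outside a cell, for which $\langle a^n,[M]\rangle$ is zero or is any prescribed negative number. They exist on blow-ups of every closed symplectic $2n$-manifold. They also exist on the product of any closed symplectic $(2n-2)$-manifold with a surface of large genus, and there the class may vanish on the surface. The proof rests on a packing of products of planar grids, obtained from an error-correcting code.
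\end{abstract}

\maketitle
\tableofcontents

\section{Notation, basic definitions and the main theorem}

The plane carries the form $dx\wedge dy$, and $\R^{2n}$ is the product of $n$ planes. Distances are measured in the supremum norm. The Hamiltonian vector field of $H$ is defined by $\iota_{X_H}\omega=-dH$, and its flow is denoted by $\varphi_H^t$.

\begin{defn}
A homeomorphism between open subsets of $\R^{2n}$ is \textbf{symplectic} if it is locally a uniform limit of symplectic embeddings. A \textbf{topological symplectic manifold} is a topological manifold with an atlas whose transition maps are symplectic homeomorphisms.
\end{defn}

By the theorem of Eliashberg and Gromov, such an atlas is an ordinary symplectic atlas as soon as its transition maps are smooth. Our examples will be smooth almost everywhere, and this gives an unambiguous meaning to their symplectic class.

\begin{defn}\label{def-class}
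Let $M$ be a closed connected topological symplectic manifold of dimension $2n\geq4$. We say that $M$ is \textbf{smooth off a cell} if we are given a subset $C\subset M$ homeomorphic to a closed cube of dimension $2n-2$, and a smooth symplectic structure $\omega$ on $M\setminus C$ whose Darboux charts are compatible with the atlas. We orient $M$ by $\omega^n$. By duality, the restriction $H^2(M;\R)\to H^2(M\setminus C;\R)$ is an isomorphism. The \textbf{symplectic class} is the unique $a\in H^2(M;\R)$ which restricts to $[\omega]$.
\end{defn}

The first constraint on a closed symplectic manifold is the inequality
\begin{equation}\label{stokes}
\langle a^n,[M]\rangle>0 .
\end{equation}
It is the reason why spheres other than $S^2$ are not symplectic. Hofer's question, whether they carry topological symplectic structures (\cite[Problem 41]{MS}), is a test of how much of \eqref{stokes} survives in the $C^0$ setting.

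There were good reasons to expect that it all survives. Symplectic homeomorphisms preserve volume. They also interact well with action: the sheaf quantization of Guillermou \cite{Guillermou} and Viterbo \cite{Viterbo} encodes filtered Floer cohomology, and it extends to spectral and $C^0$-limits (\cite{GV}, \cite{AI}). Inequality \eqref{stokes} is the statement that ties action to volume. In dimension two a closely related link does persist under limits, since the Calabi invariant extends to hameomorphisms \cite{CHMSS}. Recently Cristofaro-Gardiner and Zhang \cite{CZ} obtained the first obstructions to topological symplectic structures, by showing that in dimension four they determine bi-Lipschitz structures. They ask whether the transition maps can be made bi-Lipschitz and symplectic at once, and note that this would settle Hofer's question.

We prove that \eqref{stokes} fails in large dimension. Below, $e_1,\dots,e_\nu$ are the classes dual to the exceptional divisors of a blow-up, $\Sigma_g$ is the closed oriented surface of genus $g$, and $\sigma\in H^2(\Sigma_g;\R)$ has integral one.

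\begin{thm}[Main theorem]\label{main}
There is an integer $n_0$ such that the following holds for $n\geq n_0$.
\begin{enumerate}
\item\label{main1} Let $(M,\omega)$ be a closed connected symplectic $2n$-manifold, and let $v$ be any real number smaller than $\int_M\omega^n$. For some $\nu\geq1$ and $\kappa>0$, the oriented manifold $M\#\nu\overline{\mathbb{CP}}{}^n$ carries a topological symplectic structure, smooth off a cell, whose symplectic class is
$$a=[\omega]-\kappa(e_1+\dots+e_\nu),\qquad\text{with}\quad \langle a^n,[M\#\nu\overline{\mathbb{CP}}{}^n]\rangle=v .$$
\item\label{main2} Let $(F,\omega_F)$ be a closed connected symplectic $(2n-2)$-manifold, and let $u$ be any real number. For some $g$, the oriented manifold $\Sigma_g\times F$ carries a topological symplectic structure, smooth off a cell, whose symplectic class is
$$a=[\omega_F]+u\,\sigma .$$
\end{enumerate}
\end{thm}

Taking $v=0$ or $u=0$ gives $a^n=0$. With $M=\mathbb{CP}^n$ the examples are simply connected. The conclusion does not depend on how one might define the symplectic class in general, by sheaves or otherwise.

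\begin{cor}
Let $n\geq n_0$. Suppose that every topological symplectic $2n$-manifold is assigned a class in its second real cohomology, compatibly with restriction to open subsets, and that this class is the de Rham class for smooth symplectic manifolds. Then the $n$-th power of the class vanishes on some closed simply connected manifold.
\end{cor}

\begin{proof}
On a manifold which is smooth off a cell, such a class is the one of Definition \ref{def-class}. Apply Theorem \ref{main} (\ref{main1}) to $\mathbb{CP}^n$ with $v=0$.
\end{proof}

The main theorem is deduced from a statement about Hamiltonian isotopies. For $\rho>0$ and $v\in V=\{0,\frac12\}^{2m}$, let $O(\rho,v)\subset\R^{2m}$ be the union of the disjoint open cubes $\rho\,(v+b+(0,1)^{2m})$, $b\in\Z^{2m}$. For fixed $\rho$ these $4^m$ sets cover $\R^{2m}$. A smooth time-dependent Hamiltonian $H$, and also its time-one map, is called \textbf{$(\rho,h)$-fine} if $|H|<h$ and $H$ is compactly supported in one of the sets $O(\rho,v)$.

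\begin{thm}\label{isotopy}
Let $m\geq n_0-1$. Let $B_0\subset\R^{2m}$ be a closed cube, $X$ a compact subset of its interior, and $h,\varepsilon>0$. There is $\rho_*>0$ with the following property. If $H$ is $(\rho,h)$-fine with $\rho\leq\rho_*$ and is supported in $X$, there are a continuous function $K$ on $[0,1]\times\R^{2m}$ and a continuous path $(\psi^t)$ of homeomorphisms, both supported in $B_0$, such that:
\begin{enumerate}
\item[(a)] $|K|\leq\varepsilon$ and $\psi^1=\varphi_H^1$;
\item[(b)] $K_t=0$ and $\psi^t=\id$ for $t\leq\frac12$; for $t>\frac12$ both are smooth and $\psi^t$ is generated by $K$; and $K_t=0$ for $t\geq\frac34$;
\item[(c)] there are smooth Hamiltonians $K^j$, supported in $B_0$, such that $K^j\to K$ and $\varphi^t_{K^j}\to\psi^t$ uniformly.
\end{enumerate}
\end{thm}

Thus $\psi^t$ is a hameotopy in the sense of Oh and M\"uller \cite{OM}. The point is that $\int H$ may be huge while $K$ is tiny. The graphs of $H$ and $K$ have the same holonomy, so the region below the first can be glued to the region above the second. This inserts a large volume into a small Darboux box without changing the cohomology class.

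The idea behind Theorem \ref{isotopy} is as follows. Sikorav's trick \cite{Sikorav} divides the Hofer length of a path by $\mu$, at a bounded cost, when its support has $\mu$ disjoint copies. Up to a small error, a Hamiltonian path can be pushed into a neighbourhood of a product of fine planar grids, because the complement of this set is cheap to displace. So we need many disjoint copies of a product of grids, many more than the volume of its convex hull would allow. We translate each factor by an amount prescribed by a codeword. Two such copies still meet, but at a meeting point most coordinates reveal which two copies are involved. An average over all coordinates detects this, and has a very small gradient in each of them. It can therefore drive a Hamiltonian which separates the two copies in one additional factor and hardly moves the others.

Several ingredients have a history. Grids as barriers go back to Biran \cite{Biran} and Opshtein--Schlenk \cite{OS}. Removing crossings by moving in another factor is the idea of symplectic folding \cite{LM} and of Guth's embeddings \cite{Guth}. The commutator estimates are those of \cite{EP} and \cite{BIP}. The use of an average is suggested by gentle measurement in quantum information theory \cite{Winter}.

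\begin{rem}
The proof gives $n_0=10^{300}$, and we have not tried to improve this. We do not decide Hofer's question: our manifolds are homeomorphic to smooth symplectic manifolds, whose forms lie in other classes. What Theorem \ref{main} shows is that no extension of \eqref{stokes} to the $C^0$ setting can hold in all dimensions.
\end{rem}

\subsection*{Outline of the paper} Section \ref{s-hofer} recalls two displacement lemmas. Section \ref{s-code} contains the packing by codewords. Sections \ref{s-mesh} and \ref{s-fold} make it uniform in the mesh of the grids. In Section \ref{s-short} we use it to shorten Hamiltonian paths, and in Section \ref{s-limit} we prove Theorem \ref{isotopy}. The manifolds are built in Section \ref{s-mfd}, and Section \ref{s-last} contains complements.

\section{Recollections on Hofer's norm}\label{s-hofer}

For an open set $\Omega\subset\R^{2m}$, let $\Ham(\Omega)$ be the group of time-one maps of smooth Hamiltonians compactly supported in $[0,1]\times\Omega$. Let $\|\varphi\|_\Omega$ be the infimum of $\max|H|$ over such Hamiltonians with $\varphi_H^1=\varphi$. This norm is subadditive, and invariant under inversion and under conjugation in $\Ham(\Omega)$. Conjugation by a dilation of ratio $s$ multiplies Hamiltonians and norms by $s^2$. Concatenations of smooth paths are smoothed by reparametrizing time, which increases $\max|H|$ by an arbitrarily small amount. If $\Omega$ is a box, $\lambda\Omega$ denotes its dilate about its centre.

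\begin{lem}\label{commutator}
Let $Y\subset\Omega\subset\Omega'$, and let $b\in\Ham(\Omega')$ satisfy $b(Y)\cap\Omega=\emptyset$. If $\psi,g\in\Ham(\Omega)$ and $\psi$ is supported in $Y$, then $\|[\psi,g]\|_{\Omega'}\leq4\|b\|_{\Omega'}$.
\end{lem}

\begin{proof}
The map $b\psi^{-1}b^{-1}$ commutes with $g$, so $[\psi,g]=[[\psi,b],g]$. Now use twice that the norm of a commutator is at most twice the norm of either entry.
\end{proof}

Consequently, moving the factor $\psi$ to another place in a product of elements of $\Ham(\Omega)$ multiplies that product on the left by an element of norm at most $4\|b\|_{\Omega'}$.

\begin{lem}\label{squares}
Let $E\subset[-1,2]^2$ be a finite union of pairwise disjoint closed squares of side at most $2\ell$. There is an autonomous Hamiltonian $\mathsf h$, supported in $(-2,8)\times(-2,3)$, such that $|\mathsf h|\leq5\ell^2$ and $\varphi^1_{\mathsf h}(E)\cap[-2,3]^2=\emptyset$.
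\end{lem}

\begin{proof}
Enlarge the squares slightly to disjoint smooth discs. Join each disc to its translate by $(5,0)$ by an arc in $(-2,8)\times(-2,3)$, so that the resulting dumbbells are pairwise disjoint. This can be done one arc at a time, since finitely many disjoint discs and dumbbells do not disconnect the rectangle. The dumbbells have disjoint neighbourhoods which are discs of area less than $9\ell^2$. Identify each neighbourhood with a round disc, preserving area, so that the two ends of the dumbbell are exchanged by the half-turn. Cut off near the boundary, the half-turn is generated by a radial Hamiltonian bounded by half the area. Let $\mathsf h$ be the sum of these Hamiltonians.
\end{proof}

\section{Separating copies of a product of grids}\label{s-code}

We fix
$$N=(2\cdot30^9)^{10},\qquad k\geq25000N^2,\qquad \mathsf M=30^{9k}.$$

\begin{prop}\label{code}
There is $C_1\geq1$, depending only on $k$, with the following property. Let $0<\ell\leq1$, let $E$ be as in Lemma \ref{squares}, and let $G$ be the set of points of $[-1,2]^2$ at distance at most $\ell/(50N)$ from $(\ell\Z\times\R)\cup(\R\times\ell\Z)$. There are $\mathsf M$ Hamiltonians, supported in $(-10,10)^{2k+2}$ and bounded by $C_1$, whose time-one maps send $E\times G^k$ to pairwise disjoint sets.
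\end{prop}

\begin{proof}
A Hamming ball of radius $0.9k$ in $(\Z/N\Z)^k$ has at most $2^kN^{0.9k}$ points. A maximal family of words, any two of which differ in more than $0.9k$ places, therefore has at least $(N^{1/10}/2)^k=\mathsf M$ members. (This is the Gilbert--Varshamov bound.) Fix such words $a^1,\dots,a^{\mathsf M}$, with letters represented in $\{0,\dots,N-1\}$.

\smallskip\noindent\emph{The detecting functions.} For a point $(x,y)$ of the plane put $s(x,y)=N(x+y)/\ell\in\R/N\Z$. Choose a smooth function $\gamma:\R/N\Z\to[0,1]$, equal to $1$ on $[-\frac14,\frac14]$ and supported in $(-\frac12,\frac12)$. Choose a smooth function $\beta:\R\to[0,1]$, equal to $0$ on $(-\infty,0.6]$ and to $1$ on $[0.9,\infty)$. We may assume $|\gamma'|,|\beta'|\leq10$. For $z=(z_1,\dots,z_k)\in(\R^2)^k$ and $p\neq q$ set
$$S_{pq}(z)=\frac1k\sum_{l=1}^k\gamma\big(s(z_l)-a^q_l+a^p_l\big),\qquad \chi_p=\sum_{q<p}\beta(S_{pq}).$$
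If $a^q_l\neq a^{q'}_l$, the $l$-th terms of $S_{pq}$ and $S_{pq'}$ are not both non-zero. Hence $S_{pq}+S_{pq'}\leq1.1$ for $q\neq q'$, and near any point at most one term of $\chi_p$ is non-zero. It follows that $0\leq\chi_p\leq1$, that every partial derivative of $\chi_p$ is at most $100N/(k\ell)$ in absolute value, and that
\begin{equation}\label{detect}
S_{pq}(z)\geq0.9\quad\Longrightarrow\quad \chi_p(z)=\begin{cases}1&\text{if }q<p,\\0&\text{if }q>p.\end{cases}
\end{equation}

\smallskip\noindent\emph{The maps.} Let $\mathsf h$ be given by Lemma \ref{squares}. The time-one map of $\mathsf h(z_0)\chi_p(z)$ is
$$(z_0,z)\longmapsto\big(\varphi_{\mathsf h}^{\chi_p(z)}(z_0),\ \varphi_{\chi_p}^{\mathsf h(z_0)}(z)\big).$$
It moves each $z_l$, $l\geq1$, by at most $5\ell^2\cdot100N/(k\ell)\leq\ell/(50N)$. Let $g_p$ be this map followed by the translation of each $z_l$, $l\geq 1$, by $a^p_l\,(\ell/N,\ell/N)$. The trajectories of $E\times G^k$ stay in $[-9,9]^{2k+2}$. We cut off the Hamiltonians outside this cube, and they are then bounded in terms of $k$ alone.

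\smallskip\noindent\emph{Disjointness.} Suppose that $g_p(z_0,z)=g_q(z_0',z')$, where $q<p$ and both points lie in $E\times G^k$. Consider an index $l$ for which $D=a^q_l-a^p_l$ is non-zero, and use $\ell/N$ as the unit of length. Then $z_l-z_l'$ is within $\frac2{50}$ of $(D,D)$. Each of $z_l$ and $z_l'$ has a coordinate within $\frac1{50}$ of $N\Z$. It cannot be the same coordinate for both, because $D$ is at distance at least $1$ from $N\Z$. So one coordinate of $z_l$ is within $\frac1{50}$ of $N\Z$, and the other is within $\frac3{50}$ of $D+N\Z$. Thus $s(z_l)$ is within $\frac4{50}$ of $D$. In the same way $s(z_l')$ is within $\frac4{50}$ of $-D$.

This applies to more than $0.9k$ indices, so $S_{pq}(z)\geq0.9$ and $S_{qp}(z')\geq0.9$. By \eqref{detect}, $\chi_p(z)=1$ and $\chi_q(z')=0$. Comparing the first components gives $\varphi^1_{\mathsf h}(z_0)=z_0'$, which contradicts $\varphi^1_{\mathsf h}(E)\cap E=\emptyset$.
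\end{proof}

\section{Grids of arbitrary mesh}\label{s-mesh}

In Proposition \ref{code} the auxiliary factor $E$ has to be as fine as the grids. We now remove this restriction by decomposing a fine grid according to scale. Put
$$d=k+2,\qquad r=2d(d-1),\qquad \mathcal D=(-10,10)^{2d}.$$
For $j\geq0$ let $\Gamma_j$ be the union of the edges of the subdivision of $[0,1]^2$ into squares of side $\ell_j=2^{-j}$. For $L\geq0$ put $\eta_L=\ell_L/(100N)$, and let $Z_L\subset\R^{2d}$ be the product of $d$ copies of the closed $\eta_L$-neighbourhood of $\Gamma_L$.

\begin{prop}\label{mesh}
For every $L$ there are Poisson commuting smooth functions $T_1,\dots,T_r:\R^{2d}\to[0,1]$, compactly supported in $\mathcal D$, such that:
\begin{enumerate}
\item $T_1+\dots+T_r=1$ on $Z_L$;
\item for each $\alpha$ there are $g_{\alpha,1},\dots,g_{\alpha,\mathsf M}\in\Ham(\mathcal D)$, generated by Hamiltonians bounded by $C_1$, which send $\supp T_\alpha$ to pairwise disjoint sets.
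\end{enumerate}
\end{prop}

\begin{proof}
Write $\eta=\eta_L$. Choose smooth functions $c_{-1},c_0,\dots,c_L:\R^2\to[0,1]$ as follows.
\begin{itemize}
\item The function $c_{-1}$ equals $1$ on the $\eta$-neighbourhood of $[0,1]^2$ and is supported in its $2\eta$-neighbourhood.
\item For $j\geq0$, the function $c_j$ is supported in the set of points of $[0,1]^2$ at distance more than $\eta$ from $\Gamma_j$. It equals $1$ at those at distance at least $2\eta$.
\item Each $c_j$ equals $1$ on a neighbourhood of $\supp c_{j+1}$.
\end{itemize}
To obtain the last condition, let $c_j$ pass from $0$ to $1$ at a distance from $\Gamma_j$ which increases with $j$ inside $(\eta,2\eta)$. At each point at most one $c_j$ has non-zero differential, so these functions commute.

Put $w_j=c_{-1}-c_j$ and $\Delta_j=c_j-c_{j+1}\geq0$. Then $w_{-1}=0$, and for $j\geq0$ the function $w_j$ is supported in the $2\eta$-neighbourhood of $\Gamma_j$. The supports of $\Delta_j$ and $\Delta_{j'}$ are disjoint when $|j-j'|\geq2$. Consider
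$$b_j=\prod_{l=1}^dw_j(z_l)+\sum_{i=1}^dc_j(z_i)\prod_{l\neq i}w_j(z_l).$$
We have $b_{-1}=0$, and $b_L=1$ on $Z_L$. Pass from $b_j$ to $b_{j+1}$ by raising the index from $j$ to $j+1$ in one variable at a time. When this is done in the variable $z_{i'}$, the factor $w(z_{i'})$ increases by $\Delta_j(z_{i'})$ and $c(z_{i'})$ decreases by the same amount. The changes in the first product and in the term $i=i'$ cancel. Hence
$$b_{j+1}-b_j=\sum_{i\neq i'}T_{i,i',j},\qquad T_{i,i',j}=\Delta_j(z_{i'})\,c_*(z_i)\prod_{l\neq i,i'}w_*(z_l),$$
where $*$ is $j+1$ in the variables preceding $z_{i'}$ and is $j$ in the others.

Let the $T_\alpha$ be the sums of the $T_{i,i',j}$, $-1\leq j<L$, with $i$, $i'$ and the parity of $j$ fixed. There are $r$ of them. They commute, take values in $[0,1]$, and add up to $b_L$. This proves (1).

Fix $i$ and $i'$. On the support of $T_{i,i',j}$ we have $z_{i'}\in\supp\Delta_j$. The variable $z_i$ lies in $\supp c_j$, hence in a union of disjoint closed squares of side at most $2\ell_{j+1}$. The remaining $k$ variables lie within $2\eta\leq\ell_{j+1}/(50N)$ of $\Gamma_{j+1}$. Apply Proposition \ref{code} with $\ell=\ell_{j+1}$ in the variables other than $z_{i'}$, and call the resulting Hamiltonians $K^{j,p}$, $1\leq p\leq\mathsf M$.

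For $j$ of the given parity choose functions $\zeta_j:\R^2\to[0,1]$, with disjoint supports in $(-10,10)^2$, such that $\zeta_j=1$ near $\supp\Delta_j$. Let $g_{\alpha,p}$ be the time-one map of $\sum_j\zeta_j(z_{i'})K^{j,p}$. On $\supp T_{i,i',j}$ it fixes $z_{i'}$ and acts on the other variables by the time-one map of $K^{j,p}$. Images of pieces with the same $j$ and different $p$ are disjoint by Proposition \ref{code}. Images of pieces with different $j$ are separated by the variable $z_{i'}$. This proves (2).
\end{proof}

\section{Folding}\label{s-fold}

We add one more plane, with coordinates $(x,y)$, and use it to turn Proposition \ref{mesh} into a packing of sets. Put
$$m=d+1,\qquad A=4C_1\mathsf M^2,\qquad \mu=\lfloor\mathsf M/(7r)\rfloor,$$
$$\Omega=(\tfrac{17}4,\tfrac{19}4)\times(-A,A)\times(0,1)^{2d}\subset\R^{2m},\qquad W_L=\{(x,y,z)\in\overline\Omega\mid z\in Z_L\}.$$
Since $\mathsf M=30^{9(m-3)}$ and $7r\leq14m^2$, we have
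\begin{equation}\label{gain}
\mu\geq30^{8m}.
\end{equation}
The only restriction on $m$ is $m-3=k\geq25000N^2$. From now on, constants called $R$, $R_1$, $C_2$, $C_3$ depend only on $m$.

\begin{prop}\label{fold}
There is $R\geq30$ such that for every $L$ there are $\Psi_1,\dots,\Psi_\mu\in\Ham(R\Omega)$ sending $W_L$ to pairwise disjoint subsets of $30\Omega$.
\end{prop}

\begin{proof}
Choose a smooth function $f:\R\to[0,2]$ of integral one, supported in $(0,1)$, with $f\geq1$ on $[\frac14,\frac34]$. Put $f_i(x)=f(x-i+1)$. Consider $5$-tuples $\mathbf H=(H_1,\dots,H_5)$ of non-negative smooth functions on $\R^{2d}$, each constant outside a compact subset of $\mathcal D$, and set
$$\cR(\mathbf H)=\Big\{(x,y,z)\ \Big|\ 0\leq x\leq5,\ z\in\overline{\mathcal D},\ |y|\leq1+\sum_iH_i(z)f_i(x)\Big\}.$$
We use two moves.

\begin{lem}\label{move1}
Let $I\subset\{1,\dots,5\}$ be an interval. Suppose that $H_i=H_i'$ for $i\notin I$, that $\sum_{i\in I}H_i=\sum_{i\in I}H_i'$, and that all the functions $H_i,H_i'$ with $i\in I$ commute. Then a Hamiltonian isotopy carries $\cR(\mathbf H)$ to $\cR(\mathbf H')$ through the sets $\cR((1-t)\mathbf H+t\mathbf H')$.
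\end{lem}

\begin{proof}
Put
$$\varrho_t=1+\sum_{i\in I}\big((1-t)H_i+tH_i'\big)f_i,\qquad u_t(x,z)=-\frac1{\varrho_t(x,z)}\int_{-\infty}^x\partial_t\varrho_t(x',z)\,dx' .$$
The function $u_t$ vanishes unless $x\in\bigcup_{i\in I}[i-1,i]$. It depends on $z$ only through the commuting functions $H_i,H_i'$, $i\in I$, so the flow of the Hamiltonian $-y\,u_t(x,z)$ preserves these functions. Along this flow $\dot x=u_t$ and $\dot y=-y\,\partial_xu_t$. Since $\partial_t\varrho_t+\partial_x(\varrho_tu_t)=0$, the ratio $y/\varrho_t$ is conserved.
\end{proof}

\begin{lem}\label{move2}
Let $g\in\Ham(\mathcal D)$ be generated by $K$ with $|K|\leq C_1$, and let $c\geq0$ be a constant. A Hamiltonian isotopy carries $\cR(H_1,c,H_3,c,H_5)$ into
$$\cR(H_1,\ c+4C_1,\ H_3\circ g^{-1},\ c+4C_1,\ H_5).$$
It preserves $x$ and $\overline{\mathcal D}$, and changes $y$ by at most $4C_1$.
\end{lem}

\begin{proof}
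Use the Hamiltonian $\lambda(x)K_t(z)$, where $\lambda=1$ on $[\frac74,\frac{13}4]$, $\lambda=0$ outside $[\frac54,\frac{15}4]$, and $|\lambda'|\leq4$. Over $x\in[2,3]$ its time-one map is $\id\times g$. The coordinate $y$ changes only where $f_2\geq1$ or $f_4\geq1$, and there by at most $4C_1$.
\end{proof}

Let $T_\alpha$ and $g_{\alpha,p}$ be given by Proposition \ref{mesh}. We start from
$$\cR\Big(0,0,0,0,A\sum_\alpha T_\alpha\Big)\supset W_L,$$
and treat the indices $\alpha$ one after the other. Put $J=AT_\alpha/\mathsf M$. For $p=1,\dots,\mathsf M$ perform the sequence
\begin{align*}
(H_1,c,0,c,H_5)&\longrightarrow(H_1,\ c,\ J,\ c,\ H_5-J)\\
&\longrightarrow(H_1,\ c+4C_1,\ J\circ g_{\alpha,p}^{-1},\ c+4C_1,\ H_5-J)\\
&\longrightarrow(H_1+J\circ g_{\alpha,p}^{-1},\ c+4C_1,\ 0,\ c+4C_1,\ H_5-J).
\end{align*}
The first arrow is Lemma \ref{move1} with $I=\{3,4,5\}$. It applies because $H_5$ is a linear combination of the commuting functions $T_1,\dots,T_r$. The second arrow is Lemma \ref{move2}. The third is Lemma \ref{move1} with $I=\{1,2,3\}$. It applies because $H_1$ is a constant plus the functions $J\circ g_{\alpha,p'}^{-1}$, $p'<p$, whose supports are disjoint from that of $J\circ g_{\alpha,p}^{-1}$.

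For the same reason, the $\mathsf M$ steps together increase $H_1$ by at most $A/\mathsf M$. Before passing to the next $\alpha$, we replace $H_1$ by its initial constant value plus $A/\mathsf M$, which only enlarges the set.

At the end we reach $\cR(rA/\mathsf M,c,0,c,0)$ with $c=4C_1r\mathsf M=rA/\mathsf M$. This set is contained in
$$[0,5]\times[-3rA/\mathsf M,\,3rA/\mathsf M]\times\overline{\mathcal D}.$$
Finally translate it in the $y$ direction by $7rAp/\mathsf M$, for $p=1,\dots,\mu$. The translates are pairwise disjoint and lie in $30\Omega$. During the whole process the image of $W_L$ stays in a bounded set which does not depend on $L$. Cutting off all the Hamiltonians outside this set gives the maps $\Psi_p$.
\end{proof}

\section{Shortening Hamiltonian paths}\label{s-short}

\begin{lem}\label{shorten}
There are $R_1$ and $C_2$ with the following property. Let $(O_v)_{v\in V}$ be an open cover of $\R^{2m}$, and let $\varphi\in\Ham(\Omega)$ satisfy $\|\varphi\|_\Omega<T$. Then
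$$\varphi=e\,\varphi'\prod_{(l,v)}\psi_{l,v},$$
the product being taken over $\{1,\dots,d\}\times V$ in a fixed order, where
$$\|e\|_{R_1\Omega}\leq C_2,\qquad\|\varphi'\|_{30\Omega}<T/\mu,\qquad\|\psi_{l,v}\|_{\Omega\cap O_v}<T .$$
\end{lem}

\begin{proof}
Take $R_1=10R$, so that $R\Omega$ is displaced from itself by some $b_0\in\Ham(R_1\Omega)$. Let $H$ generate $\varphi$, with $|H|<T$. Let $(f_v)$ be a smooth partition of unity near $\overline\Omega$, with compact supports in the sets $O_v$. We shall choose $L$ very large. Write $\eta=\eta_L$. In this proof, the constants implied by $O(\cdot)$ may depend on $H$ and on the $f_v$, but not on $L$.

\smallskip\noindent\emph{Step 1: a partition of unity.} Choose a smooth function $\varpi:\R^2\to[0,1]$, equal to $1$ on the $\eta/3$-neighbourhood of $\Gamma_L$ and supported in its $\eta$-neighbourhood, with $d\varpi=O(1/\eta)$. Fix a smooth function $\zeta:[0,1]\to[0,1]$, equal to $0$ on $[0,\frac13]$ and to $1$ on $[\frac23,1]$. Put $\zeta_l=\zeta(\varpi(z_l))$, and
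$$u_0=\prod_{l=1}^d\zeta_l,\qquad u_{l,v}=f_v\,(1-\zeta_l)\prod_{l'<l}\zeta_{l'}.$$
These functions add up to $1$ on $\Omega$. List them as $u_0,u_1,\dots,u_{r_0}$, with $r_0=d\,|V|$, and put $U_i=u_0+\dots+u_i$.

The vector field of $U_iH$ is $O(1/\eta)$. Moreover
$$\{U_iH,\varpi(z_l)\}=O(1/\eta).$$
Indeed all the $\zeta_{l'}$ commute with $\varpi(z_l)$, so only the derivatives of $H$ and of the $f_v$ contribute. We can therefore divide $[0,1]$ into $O(1/\eta)$ intervals, on each of which the flows of all the $U_iH$ have two properties. They change each function $\varpi(z_l)$ by less than $\frac14$, and they move points by less than the distance from each $\supp f_v$ to the complement of $O_v$.

\smallskip\noindent\emph{Step 2: fragmentation.} On one of these intervals, let $\phi_i^t$ be the flow of $U_iH$ starting from the identity. The flow of $H$ is
$$\phi_{r_0}=\phi_0\cdot(\phi_0^{-1}\phi_1)\cdots(\phi_{r_0-1}^{-1}\phi_{r_0}).$$
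The first factor is generated by $u_0H$, which is supported in $W_L$. The factor $\phi_{i-1}^{-1}\phi_i$ is generated by $(u_iH)_t\circ\phi_{i-1}^t$. All these Hamiltonians are smaller than $T$ in absolute value. If $u_i=u_{l,v}$, the last one is supported in
$$Y_{l,v}=\Omega\cap O_v\cap\{\varpi(z_l)\leq\tfrac{11}{12}\}.$$
On $Y_{l,v}$ the variable $z_l$ lies in a union of disjoint closed squares of side less than $\ell_L$. By Lemma \ref{squares}, with a cut-off in the other variables, $Y_{l,v}$ is displaced from $\Omega$ by an element of $\Ham(30\Omega)$ of norm at most $5\ell_L^2$.

\smallskip\noindent\emph{Step 3: reordering.} We have written $\varphi$ as a product of $O(1/\eta)$ factors, each with a label in $\{0,\dots,r_0\}$. Sort them by label, keeping the order among factors with the same label. This requires moving each factor with non-zero label once. By Lemma \ref{commutator} we get
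$$\varphi=e_1\,\theta\prod_{(l,v)}\psi_{l,v},\qquad\|e_1\|_{R_1\Omega}=O(\ell_L^2/\eta)=O(\ell_L).$$
The time intervals have total length one. So $\theta$ and $\psi_{l,v}$ are generated by Hamiltonians smaller than $T$ in absolute value, supported in $W_L$ and in $Y_{l,v}$ respectively. Fix $L$ so large that $\|e_1\|_{R_1\Omega}\leq1$.

\smallskip\noindent\emph{Step 4: Sikorav's trick.} Dividing time into $\mu$ equal parts, write $\theta=\theta_1\cdots\theta_\mu$, where each $\theta_p$ is generated by a Hamiltonian supported in $W_L$ and smaller than $T/\mu$ in absolute value. With $\Psi_p$ as in Proposition \ref{fold}, put
$$\varphi'=\prod_{p=1}^\mu\Psi_p\theta_p\Psi_p^{-1}.$$
The Hamiltonians of the factors have disjoint supports in $30\Omega$, so $\|\varphi'\|_{30\Omega}<T/\mu$. By Lemma \ref{commutator}, each factor differs from $\theta_p$ by an element of norm at most $4\|b_0\|_{R_1\Omega}$. Hence $\theta=e_2\varphi'$ with $\|e_2\|_{R_1\Omega}\leq4\mu\|b_0\|_{R_1\Omega}$. We take $e=e_1e_2$.
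\end{proof}

By conjugation, the lemma holds for every translate of $s\Omega$, with $C_2$ replaced by $s^2C_2$. When we iterate it the box grows, but by \eqref{gain} it grows much more slowly than the length decreases.

\begin{prop}\label{cube}
There is $C_3\geq1$ with the following property. Let $Q\subset\R^{2m}$ be an open cube of side $\rho$, let $h\geq\rho^2$, and put
$$\Lambda=C_3\,(h/\rho^2)^{1/(8m)}.$$
There is a finite sequence $v_1,\dots,v_q$ in $V$, depending only on $h/\rho^2$, such that for every $\rho'>0$, every $\varphi\in\Ham(Q)$ with $\|\varphi\|_Q<h$ can be written as
$$\varphi=e\,\psi_1\cdots\psi_q,\qquad\|e\|_{\Lambda Q}<\Lambda^2\rho^2,\qquad\|\psi_i\|_{\Lambda Q\cap O(\rho',v_i)}<h .$$
\end{prop}

\begin{proof}
After rescaling we may assume $\rho=1$. The sets $O(\rho',v)$ become some other open cover indexed by $V$, which is all we need. Let $\Omega_0\supset Q$ be the translate of $2\Omega$ with the same centre as $Q$. Let $J\geq1$ be minimal with $\mu^J\geq h$. By \eqref{gain}, $30^J\leq30\,h^{1/(8m)}$.

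Put $\varphi_0=\varphi$. For $j=0,\dots,J-1$ apply Lemma \ref{shorten} to $\varphi_j$ in the box $30^j\Omega_0$, with $T=h/\mu^j$. We obtain $\varphi_j=e_j\varphi_{j+1}\Pi_j$, where $\Pi_j$ is a product of $d\,|V|$ factors of the required kind, in a fixed order of types. Then
$$\varphi=(e_0\cdots e_{J-1}\varphi_J)\,\Pi_{J-1}\cdots\Pi_0 .$$
All the maps are generated by Hamiltonians supported in $30^JR_1\Omega_0$. The norm of the first bracket is at most $1+4C_2\sum_{j<J}900^j$. The result follows for a suitable $C_3$.
\end{proof}

\section{Passing to the limit}\label{s-limit}

We prove Theorem \ref{isotopy}, with $n_0=10^{300}$. Then $m\geq n_0-1$ implies $m-3\geq25000N^2$, so the previous sections apply. Fix $h$. For $\rho\leq\min(1,\sqrt h)$ let $\Lambda=\Lambda(\rho)$ and $q=q(\rho)$ be as in Proposition \ref{cube}, and put
$$B(\rho)=\lceil\Lambda\rceil^{2m},\qquad\delta(\rho)=B(\rho)\,\Lambda^2\rho .$$
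Since $\Lambda$ is a constant times $\rho^{-1/(4m)}$, we have $\delta(\rho)=O(\rho^{1-(2m+2)/(4m)})$. Thus $\delta(\rho)\to0$ as $\rho\to0$.

\begin{lem}\label{refine}
For every $\rho'>0$, a $(\rho,h)$-fine map $\psi$ is a product of $B(\rho)$ blocks $e\,\psi_1\cdots\psi_q$ of the following form. Each $\psi_i$ is $(\rho',h)$-fine. Each $e$ is generated by a Hamiltonian bounded by $\Lambda^2\rho^2$, whose flow moves points by at most $\Lambda\rho$. All the Hamiltonians involved are supported within distance $\Lambda\rho$ of the support of the given Hamiltonian of $\psi$.
\end{lem}

\begin{proof}
The map $\psi$ is a finite product of commuting maps $\varphi_Q$, one for each cube $Q$ of $O(\rho,v)$ meeting the support of its Hamiltonian, and $\|\varphi_Q\|_Q<h$. Group the cubes into $B(\rho)$ classes, according to the residue of their index in $\Z^{2m}$ modulo $\lceil\Lambda\rceil$. Within a class the cubes $\Lambda Q$ are pairwise disjoint. Apply Proposition \ref{cube} to each $\varphi_Q$, and multiply together the factors in the same position over all the cubes of the class.
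\end{proof}

\begin{proof}[Proof of Theorem \ref{isotopy}]
Choose $0<\varepsilon'\leq\varepsilon/16$ such that the closed $2\varepsilon'$-neighbourhood of $X$ lies in the interior of $B_0$. Choose $\rho_*\leq\min(1,\sqrt h)$ such that $\delta(\rho)\leq\varepsilon'$ for $\rho\leq\rho_*$. Put $\rho_0=\rho$ and $q_0=1$. Define inductively $q_{j+1}=q_jB(\rho_j)q(\rho_j)$, and then choose $\rho_{j+1}\leq\rho_*$ so small that
\begin{equation}\label{choice}
q_j\,\delta(\rho_j)\leq4^{-j}\varepsilon'
\end{equation}
holds with $j+1$ in place of $j$. This is possible because $q_{j+1}$ does not depend on $\rho_{j+1}$.

Let $g_0=\varphi_H^1$. Suppose that $g_j$ is a product of $q_j$ maps which are $(\rho_j,h)$-fine. Apply Lemma \ref{refine} to each of them, with $\rho'=\rho_{j+1}$. Let $g_{j+1}$ be obtained from the resulting expression by deleting all the factors $e$. It is a product of $q_{j+1}$ maps which are $(\rho_{j+1},h)$-fine.

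Replacing each factor $e$ by its flow gives a smooth path $\gamma_j^t$ from $g_{j+1}$ to $g_j$. The Hamiltonian of this path is a sum of the Hamiltonians of the factors $e$, composed with diffeomorphisms. So it is bounded by
$$q_jB(\rho_j)\Lambda(\rho_j)^2\rho_j^2\leq4^{-j}\varepsilon' .$$
A $(\rho_{j+1},h)$-fine map moves points by at most $\rho_{j+1}$. Hence $\gamma_j^t$ moves points by at most
$$q_jB(\rho_j)\Lambda(\rho_j)\rho_j+q_{j+1}\rho_{j+1}\leq2\cdot4^{-j}\varepsilon' .$$
All supports stay within $\sum_j\Lambda(\rho_j)\rho_j<2\varepsilon'$ of $X$, by \eqref{choice}.

Put $t_j=\frac12+2^{-j-2}$. Let $\psi^t$ run through $\gamma_j$ on the interval $[t_{j+1},t_j]$, reparametrized so as to be stationary near the ends and to have speed at most $2^{j+4}$. Set $\psi^t=\id$ for $t\leq\frac12$, and $\psi^t=g_0$ for $t\geq\frac34$. Let $K$ be the Hamiltonian of this path for $t>\frac12$, and $K=0$ for $t\leq\frac12$. On $[t_{j+1},t_j]$ we have $|K|\leq16\cdot2^{-j}\varepsilon'$. So $K$ and $\psi^t$ are continuous at $t=\frac12$, and (a) and (b) hold.

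Finally let $K^j$ equal $K$ for $t\geq t_j$ and $0$ for $t\leq t_j$. It is smooth, and its flow is $\psi^tg_j^{-1}$ for $t\geq t_j$. Since $g_j\to\id$ uniformly, (c) follows.
\end{proof}

\section{Construction of the manifolds}\label{s-mfd}

From now on $m=n-1$. We fix an open cube $B\subset\R^{2m}$, and smaller concentric closed cubes $X\subset B_0\subset B$.

For small $\rho$ choose a smooth function $P_\rho:\R^{2m}\to[0,1]$, supported in $X\cap O(\rho,0)$, as follows. In each cube of $O(\rho,0)$ contained in $X$, it equals $1$ on the concentric cube of half the side. The total volume of these half cubes is bounded below by a constant $c_0>0$ which does not depend on $\rho$.

\subsection{The gluing map}

Let $H$, $K$ and $\psi^t$ be as in Theorem \ref{isotopy}. The map
$$\cS_H(t,y,z)=\big(t,\ y+H_t(\varphi_H^tz),\ \varphi_H^tz\big)$$
preserves $dt\wedge dy+\omega$. Define the homeomorphism $\cS_K$ by the same formula, using $K$ and $\psi^t$. By property (c), it is a uniform limit of symplectic diffeomorphisms. Hence
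$$\cS=\cS_K\circ\cS_H^{-1}$$
is a symplectic homeomorphism, and so is its inverse. It has the following properties.
\begin{itemize}
\item For every $s$ it carries $\{y=H_t(z)+s\}$ onto $\{y=K_t(z)+s\}$.
\item It is the identity where $z\notin B_0$, and it is a smooth symplectomorphism where $t\neq\frac12$.
\item In the coordinates $(t,z)$ on these graphs it is given by the loop $t\mapsto\psi^t(\varphi_H^t)^{-1}$ of homeomorphisms supported in $B_0$. This loop is contractible by the Alexander trick.
\end{itemize}

We shall use $\cS$ to glue a region $\{y\leq H\}$ to a region $\{y\geq K\}$, or the other way round. To get an atlas, enlarge both regions by a small width $s_0$, and identify $\{|y-H|<s_0\}$ with $\{|y-K|<s_0\}$ by $\cS$. The result is a topological symplectic manifold. It is smooth off the cell
$$C=\{t=\tfrac12,\ z\in B_0\}$$
of the gluing hypersurface.

\subsection{Blow-ups}

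\begin{proof}[Proof of Theorem \ref{main} (\ref{main1})]
If $B$ and $\varepsilon$ are small enough, $M$ contains a Darboux box
$$U=(-1,2)\times(-2\varepsilon,2\varepsilon)\times B,$$
with coordinates $(t,y,z)$ and with closure in a Darboux chart. Let $h$ be large, let $f$ be the bump function from Section \ref{s-fold}, and put $H_t(z)=h\,f(t)P_\rho(z)\geq0$. This Hamiltonian is $(\rho,3h)$-fine. For small $\rho$, Theorem \ref{isotopy} gives $K$ with $|K|\leq\varepsilon$.

Extend $H$ and $K$ by zero for $t\notin[0,1]$. Since $\psi^1=\varphi_H^1$, the map $\cS$ is the identity for $t\leq0$ and for $t\geq1$. Use it to glue the regions
$$U_-=\{-2\varepsilon<y\leq H_t(z)\}\qquad\text{and}\qquad U_+=\{K_t(z)\leq y<2\varepsilon\},$$
where $t\in(-1,2)$ and $z\in B$. Call the result $U'$. Outside a compact set, $U'$ is canonically the complement of a compact set in $U$. So we may replace $U$ by $U'$ in $M$, and obtain a closed topological symplectic manifold $M'$.

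Rescaling in the $y$ direction identifies $U_\pm$ with the two halves of $U$, and the gluing loop is contractible. Hence there is a homeomorphism $M'\to M$ which is the identity outside $U$. The restriction $H^2(M;\R)\to H^2(M\setminus\overline U;\R)$ is injective, so the symplectic class of $M'$ is $[\omega]$.

The interior of $U_-$ is smooth. It contains the boxes formed by the points with $\frac14<t<\frac34$, with $0<y<h/2$, and with $z$ in one of the half cubes on which $P_\rho=1$. Their total volume is at least $c_0h/4$. For small $\rho$ they therefore contain a family of disjoint closed Euclidean balls of radius $\rho/8$, whose total volume is at least $c_1h$. Here $c_1>0$ depends neither on $h$ nor on $\rho$.

A ball of capacity $\kappa$ satisfies $\int\omega^n=\kappa^n$. We choose $h$ large at the outset, and then shrink all the balls by the same factor. In this way we obtain $\nu$ disjoint balls of capacity $\kappa$ with
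$$\nu\kappa^n=\int_M\omega^n-v .$$
Perform the symplectic blow-up of these balls (see \cite{MP}). This takes place in the smooth part of $M'$, away from $C$. The result is homeomorphic to $M\#\nu\overline{\mathbb{CP}}{}^n$ and is smooth off a cell. Its symplectic class restricts to $[\omega]$ on $M\setminus\overline U$, and takes the value $\kappa$ on a line in each exceptional divisor. So $a=[\omega]-\kappa\sum e_i$, and $a^n$ evaluates to $\int_M\omega^n-\nu\kappa^n=v$.
\end{proof}

\subsection{Products with a surface}

\begin{proof}[Proof of Theorem \ref{main} (\ref{main2})]
Place $B$ in a Darboux chart of $F$. Let $H=-hP_\rho$, regarded as an autonomous Hamiltonian on $F$, and let $s$ be its mean value. There is $c_2>0$, independent of $h$ and $\rho$, such that $s\leq-c_2h$. Choose $h$ so large that $2-c_2h<u$. Then choose $\rho$ so small that Theorem \ref{isotopy} gives $K$ with $|K|\leq1$.

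Extend $K$ periodically in $t$, and extend the path by $\psi^{t+1}=\psi^t\varphi_H^1$. Then $\cS$ commutes with $t\mapsto t+1$. So it is defined on $\R/\Z\times\R\times F$.

By Banyaga's theorem \cite{Banyaga}, the universal cover of $\Ham(F)$ is a perfect group. Thus every path from the identity is homotopic, with fixed ends, to a product of commutators of paths. In terms of connections (see \cite[Chapter 9]{Polterovich}), every path is the boundary holonomy of a flat Hamiltonian connection on $\Sigma'\times F$, where $\Sigma'$ is a compact surface of some genus $g$ with one boundary component. We therefore obtain a $1$-form $\mathsf A$ on $\Sigma'$, with values in the functions of mean zero on $F$, which has zero curvature and satisfies
$$\mathsf A=-(H-s)\,dt$$
on a collar $\{(t,y)\in\R/\Z\times[0,y_0)\}$ of the boundary.

Flatness means that $\omega_F+d\mathsf A$ has a two-dimensional kernel transverse to the fibres. Consequently
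$$\omega'=\omega_{\Sigma'}+\omega_F+d\mathsf A$$
is symplectic for any area form $\omega_{\Sigma'}$. We choose $\omega_{\Sigma'}$ equal to $dt\wedge dy$ near the boundary, with total area $u-s-2>0$. Near the boundary we have $\omega'=dt\wedge d(y+H)+\omega_F$. So the map $(t,y,z)\mapsto(t,y+H(z),z)$ identifies a collar of $(\Sigma'\times F,\omega')$ with a collar of the region $\{y\geq H\}$.

Use $\cS$ to glue $\Sigma'\times F$ to the cap
$$\{(t,y,z)\in\R/\Z\times\R\times F\mid-2\leq y\leq K_t(z)\},$$
in which each circle $\R/\Z\times\{-2\}\times\{z\}$ is collapsed to a point. Near these points the cap is the product of a standard disc with $F$. We obtain a closed topological symplectic manifold which is smooth off a cell. It is homeomorphic to $\Sigma_g\times F$, because the gluing loop is contractible.

On $\Sigma'\times F$ the form $\omega'$ is cohomologous to $\omega_F$. Hence $a=[\omega_F]+u'\sigma$ for some $u'$. To compute $u'$, choose $z_0\in F\setminus B_0$. The surface $\Sigma_g\times\{z_0\}$ lies in the smooth part. Its area in the cap is $2$. Its area in $\Sigma'\times F$ is
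$$\int_{\Sigma'}\omega_{\Sigma'}+\int_{\partial\Sigma'}\mathsf A(z_0)=(u-s-2)+s .$$
So $u'=u$.
\end{proof}

\section{Complements and questions}\label{s-last}

\subsection{The Calabi invariant}
Apply Theorem \ref{isotopy} to $H=hP_\rho$, with $h$ large compared with $\varepsilon$. The map $\varphi_H^1$ is then the endpoint of two hameotopies whose Hamiltonians have different integrals. So for $m\geq n_0-1$ the integral of the Hamiltonian does not define a homomorphism on the hameomorphism group of $\R^{2m}$. For $m=1$ it does, by \cite{CHMSS}.

\subsection{Bi-Lipschitz atlases}
A bi-Lipschitz symplectic atlas defines a closed flat $2$-form, whose top power is positive almost everywhere. Its class therefore satisfies \eqref{stokes}. So when $v\leq0$ or $u\leq0$, the smooth structure of our examples outside a small neighbourhood of the cell does not extend to any bi-Lipschitz symplectic atlas. This is a negative answer, in large dimension, to the relative form of the question in \cite{CZ}.

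\subsection{Questions}
Our construction needs a large number of factors, and it always leaves a non-zero class. Three questions remain.
\begin{enumerate}
\item Does \eqref{stokes} hold for topological symplectic $4$-manifolds, and what is the lowest dimension in which it fails?
\item Can the symplectic class of a closed topological symplectic manifold be zero?
\item Can a closed topological symplectic manifold have no class at all in $H^2$ with non-zero top power?
\end{enumerate}

\end{document}
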